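\documentclass[12pt, a4paper]{amsart}
\usepackage[left=3cm, right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\title[Small covolumes in a simple Kazhdan group]{A simple Kazhdan group with lattices\\ of arbitrarily small covolume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\triv}{\{1\}}

\begin{document}

\begin{abstract}
We construct a non-discrete, compactly generated, topologically simple locally compact group with Kazhdan's property (T) that contains an infinite ascending chain of cocompact lattices. The covolumes of its cocompact lattices are dense in $(0,\infty)$. The theorems of Kazhdan--Margulis and of H.~C.~Wang therefore do not extend to simple Kazhdan groups. By a change of coefficient ring, the lattices can be made to contain any given countable group.
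\end{abstract}
\maketitle

\section{Lattices in simple Kazhdan groups}

\begin{flushright}
\itshape\small
There's plenty of room at the bottom.\upshape\\
\smallskip
Richard Feynman, 1959
\end{flushright}

\bigskip

Three classical theorems constrain the lattices of a connected, non-compact simple Lie group with trivial centre.
\begin{itemize}
\item A lattice is contained in only finitely many lattices, by \cite{Wang67}.
\item There is an identity neighbourhood $U$ such that every lattice has a conjugate meeting $U$ trivially, by \cite{KM}. Hence the covolumes are bounded away from $0$.
\item Unless the group is locally isomorphic to $\SL_2(\mathbf R)$ or $\SL_2(\mathbf C)$, only finitely many conjugacy classes of lattices have covolume below a given bound, by \cite{Wang72}.
\end{itemize}
H.~Bass and R.~Kulkarni \cite[Theorem~7.1]{BK} showed that all three statements fail for the automorphism group of a regular tree of degree at least $5$, although that group has a simple open subgroup of index $2$. The study of covolumes and of ascending chains of lattices in other totally disconnected groups is one of the themes of the problem list \cite{FHT}. A.~Thomas found infinite ascending chains of lattices for right-angled buildings \cite{Thomas06}, and non-discrete sets of covolumes for Davis complexes \cite{Thomas12}. In those examples the lattices have unbounded actions on trees or on CAT($0$) cube complexes, so the ambient group does not have Kazhdan's property (T).

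There are also positive results, due to M.~Burger and S.~Mozes \cite{BM_Wang} and to P.-E.~Caprace and A.~Le Boudec \cite{CLB}. Consider a product of at least two non-discrete, compactly generated, topologically simple, totally disconnected locally compact groups. By \cite[Theorem~A]{CLB}, the first statement above holds for a lattice with dense projections in such a product, provided that the lattice is cocompact or that the product has (T).

These results leave out the case of a single factor with property (T). Do the theorems of Kazhdan--Margulis and Wang hold in every topologically simple locally compact Kazhdan group? Some assumption on normal subgroups is needed, as the lattices $2^{-n}\mathbf Z^3 \rtimes \SL_3(\mathbf Z)$ in the Kazhdan group $\mathbf R^3 \rtimes \SL_3(\mathbf R)$ show. For simple groups the question was open, as far as we know. We show that all three theorems fail.

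Let $k$ be the field of order $q = 2^{10}$. Set $R = k[t]$ and $A = \SL_3(R)$, and let $V = R^3$ be the natural $A$-module, with standard basis $e_1, e_2, e_3$. Fix a subgroup $S$ of order $4$ in the additive group of $k$, and write $S^* = S \setminus \{0\}$. Each $s \in S$ acts on the $k$-algebra $R$ by $t \mapsto t+s$, hence entrywise on $V$ and on $A$. We denote these actions by $x \mapsto {}^s x$. Choose an isomorphism $s \mapsto v_s$ from $S$ to the subgroup $\{0, e_1, e_2, e_1+e_2\}$ of $V$, and put
$$
A_s = \{a \in A \mid {}^s a = a \text{ and } a v_s = v_s\} \qquad (s \in S^*).
$$
Since $S$ is abelian and fixes $v_s$, the subgroup $A_s$ is invariant under $S$. Let $B$ be a second copy of $A$, with corresponding subgroups $B_s$.

\begin{thm}\label{thm:main}
The group
$$
\Gamma = \langle A, B \mid [A_s, B_s] = 1 \text{ for all } s \in S^* \rangle
$$
has a quotient that is a cocompact lattice in a non-discrete, compactly generated, topologically simple, totally disconnected locally compact group $G$ with Kazhdan's property (T), such that the following hold.
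\begin{enumerate}[(i)]
\item The group $G$ contains an infinite strictly ascending chain $\Lambda_0 < \Lambda_1 < \cdots$ of cocompact lattices.
\item For every identity neighbourhood $U$ of $G$, there is a cocompact lattice all of whose conjugates meet $U$ non-trivially.
\item The covolumes of the cocompact lattices of $G$ form a dense subset of $(0, \infty)$.
\end{enumerate}
\end{thm}

A presentation of the same shape, with two finite groups in place of $A$ and $B$, defines the hyperbolic Kazhdan group of \cite{Caprace}. Our proof of property (T) uses angles between spaces of fixed vectors, a method developed in \cite{DJ}, \cite{EJ} and \cite{Kassabov}. The description of automorphisms of a graph by their local actions, and its use to show that non-discrete normal subgroups are large, go back to \cite{BM}. Enlarging a lattice by finite groups of symmetries of a splitting, or of a complex of groups, is an idea found in \cite{BK} and \cite{Thomas12}. Here the enlargement can be performed in two ways, one attached to $A$ and one to $B$. Either of them produces the chain of lattices, and the two together force simplicity.

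We establish Theorem~\ref{thm:main} in four steps.
\begin{itemize}
\item In a unitary representation of $A$ without invariant vectors, the fixed spaces of the three groups $A_s$ are almost orthogonal (Proposition~\ref{prop:angles}). It follows that $\Gamma$ has (T) (Proposition~\ref{prop:T}).
\item The compact dual of $V$ acts on a Cayley graph of $\Gamma$ by twisting the cosets of $B$, and in a second way by twisting the cosets of $A$ (Proposition~\ref{prop:twists}). Let $H$ be the closed group generated by $\Gamma$ and these two compact groups.
\item Every proper closed normal subgroup of $H$ lies in $\Gamma$ (Proposition~\ref{prop:normal}). We define $G$ as the quotient of $H$ by the largest one (Corollary~\ref{cor:simple}).
\item The finite $A$-invariant groups of twists yield lattices in $G$ that witness (i), (ii) and (iii) (Proposition~\ref{prop:covol}).
\end{itemize}

\section{Elementary matrices and angles}\label{sec:angles}

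For $i \neq j$ and $f \in R$, we denote by $x_{ij}(f)$ the \textbf{elementary matrix} with entry $f$ in position $(i,j)$. These matrices generate $A$, since $R$ is Euclidean. They satisfy $[x_{ij}(f), x_{jl}(f')] = x_{il}(ff')$ whenever $i, j, l$ are distinct.

\begin{lem}\label{lem:basic}
\begin{enumerate}[(i)]
\item The orbit $Ae_1$ generates the additive group $V$.
\item The group $V$ has no non-zero finite $A$-invariant subgroup.
\item For each $s \in S^*$, the elements $a^{-1}\cdot{}^s a$ with $a \in A$ generate $A$.
\end{enumerate}
\end{lem}

\begin{proof}
If $v \in V$ has $j$-th coordinate $f'$, then $x_{ij}(f)v - v = ff'e_i$. This proves (ii). It also proves (i), since $Ae_1$ contains $e_2$ and $e_3$.

The subgroup generated by the elements in (iii) is normal, in view of the identity
$$
(ay)^{-1}\cdot{}^s(ay) = y^{-1}(a^{-1}\cdot{}^s a)y \cdot (y^{-1}\cdot{}^s y).
$$
It contains $x_{ij}(t)^{-1}x_{ij}(t+s) = x_{ij}(s)$, hence also $[x_{ij}(s), x_{jl}(f)] = x_{il}(sf)$ for all $f \in R$. Since $s$ is invertible, it contains every elementary matrix.
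\end{proof}

Given a unitary representation of a group and a subgroup $X$, we write $P(X)$ for the orthogonal projection onto the space of $X$-fixed vectors. We shall use that orthogonal projections $P_1, \dots, P_n$ of a Hilbert space $\mathcal H$ satisfy
\begin{equation}\label{eq:sum}
\|P_1 + \dots + P_n\| \leq 1 + (n-1) \max_{i \neq j} \|P_iP_j\|.
\end{equation}
Indeed, if $T \colon \bigoplus_i P_i\mathcal H \to \mathcal H$ is the summation map, then $TT^* = \sum_i P_i$, while $T^*T$ is the block matrix $(P_iP_j)$.

The next estimate is a special case of the results on groups of nilpotency class two in \cite[\S4]{EJ}. We include its short proof.

\begin{lem}\label{lem:Heis}
Let $W, W'$ be finite-dimensional $k$-subspaces of $R$, and let $X = x_{ij}(W)$ and $Y = x_{jl}(W')$, where $i, j, l$ are distinct. In every unitary representation of $\langle X, Y \rangle$ without non-zero invariant vectors, we have $\|P(X)P(Y)\| \leq q^{-1/2}$.
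\end{lem}

\begin{proof}
The group $\langle X, Y\rangle$ is finite, so we may assume that the representation is irreducible. The central subgroup $[X, Y]$ then acts by a character $\chi$. If $\chi$ is trivial, then $P(X)$ and $P(Y)$ commute, and their product is $P(\langle X, Y\rangle) = 0$.

Otherwise, the set
$$
W_0 = \{w' \in W' \mid \chi(x_{il}(ww')) = 1 \text{ for all } w \in W\}
$$
is a proper $k$-subspace of $W'$. For $w' \in W' \setminus W_0$, the element $x_{jl}(w')$ maps the $X$-fixed vectors into an eigenspace of $X$ with non-trivial character, so that $P(X)x_{jl}(w')P(X) = 0$. Averaging over $w' \in W'$, we obtain
$$
\|P(X)P(Y)\|^2 = \|P(X)P(Y)P(X)\| \leq |W_0|/|W'| \leq 1/q,
$$
as required.
\end{proof}

Property (T) for $A$ is classical. What we need in addition is the following numerical bound.

\begin{prop}\label{prop:angles}
The group $A$ is finitely generated and has (T). In every unitary representation of $A$ without non-zero invariant vectors, we have
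$$
\Big\|\sum_{s \in S^*} P(A_s)\Big\| \leq \frac 4 3.
$$
\end{prop}

\begin{proof}
Let $r, s \in S^*$ be distinct. In view of (\ref{eq:sum}), the bound will follow from $\|P(A_s)P(A_r)\| \leq 1/6$. After conjugating by an element of $\SL_3(\mathbf F_2)$, which is fixed by $S$, we may assume that $v_r = e_1$ and $v_s = e_2$. Consider the finite groups
$$
X_1 = x_{12}\big(k + k(t^2+rt)\big), \qquad X_2 = x_{23}(k), \qquad X_3 = x_{31}\big(k + k(t^2+st)\big).
$$
The groups $X_1$ and $X_2$ lie in $A_r$, and $X_3$ lies in $A_s$.

The group $\langle X_1, X_2, X_3\rangle$ contains $\SL_3(k)$, and in particular the permutation matrices. Hence the set of those $f \in R$ such that it contains $x_{ij}(f)$ is independent of $(i,j)$, and is a subring. That subring contains $k$ and $(r+s)t$, so it equals $R$. Thus $X_1, X_2, X_3$ generate $A$.

Set $\varepsilon = q^{-1/2} = 1/32$, $E_i = P(X_i)$ and $F_i = 1 - E_i$. Let $i \neq j$. On the space of $\langle X_i, X_j\rangle$-fixed vectors, both $F_i$ and $F_j$ vanish. On its orthogonal complement, Lemma~\ref{lem:Heis} gives $\|E_iE_j\| \leq \varepsilon$, hence $F_i + F_j \geq 1 - \varepsilon$ by (\ref{eq:sum}). On the whole space we therefore have
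$$
\|E_iE_j - E_jE_i\| \leq 2\varepsilon \qquad \text{and} \qquad (F_i+F_j)^2 \geq (1-\varepsilon)(F_i+F_j).
$$
The second inequality reads $F_iF_j + F_jF_i \geq -\varepsilon(F_i+F_j)$. It follows that the positive operator $\Delta = F_1+F_2+F_3$ satisfies $\Delta^2 \geq (1-2\varepsilon)\Delta$. Its kernel is the space of $A$-fixed vectors, which is zero. Hence $\Delta \geq 1 - 2\varepsilon$. As the groups $X_i$ are finite, this excludes almost invariant vectors, and $A$ has (T).

Let now $v$ be a unit vector and $u = E_3E_2E_1v$. The commutator bound yields $F_3u = 0$, $\|F_2u\| \leq 2\varepsilon$ and $\|F_1u\| \leq 4\varepsilon$. Therefore
$$
(1-2\varepsilon)\|u\|^2 \leq \langle \Delta u, u\rangle \leq 20\varepsilon^2,
$$
so that $\|u\|^2 \leq 1/48$. Since $P(A_s)P(A_r) = P(A_s)E_3E_2E_1P(A_r)$, we conclude that $\|P(A_s)P(A_r)\| \leq 1/6$.
\end{proof}

\section{Commuting subgroups and property (T)}\label{sec:T}

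The presentation of $\Gamma$ provides retractions $\pi_A \colon \Gamma \to A$ and $\pi_B \colon \Gamma \to B$, which kill $B$ and $A$ respectively. We may thus view $A$ and $B$ as subgroups of $\Gamma$.

\begin{prop}\label{prop:T}
The group $\Gamma$ has property (T).
\end{prop}

\begin{proof}
A countable group has (T) if and only if each of its affine isometric actions on a real Hilbert space has a fixed point, see \cite[Theorem~2.12.4]{BHV}. Consider such an action of $\Gamma$. Let $\mathcal A, \mathcal B, \mathcal A_s, \mathcal B_s$ be the fixed point sets of $A, B, A_s, B_s$. They are closed affine subspaces, and they are non-empty by Proposition~\ref{prop:angles}.

Let $y$ be any point. If we take the projection of $y$ to $\mathcal A$ as the origin, then $A$ acts linearly and $y$ is orthogonal to the $A$-fixed vectors. Applying Proposition~\ref{prop:angles} to the complexification of the orthogonal complement of those vectors, we get
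\begin{equation}\label{eq:dist}
\sum_{s \in S^*} d(y, \mathcal A_s)^2 \geq \frac 5 3\, d(y, \mathcal A)^2.
\end{equation}
The same holds with $B$ in place of $A$.

Let $x \in \mathcal A$, $y \in \mathcal B$ and $s \in S^*$. The group $A_s$ fixes $x$, and it preserves $\mathcal B_s$ because it commutes with $B_s$. Hence it fixes the projection $x'$ of $x$ to $\mathcal B_s$. By Pythagoras' theorem,
$$
d(x,y)^2 = d(x,x')^2 + d(x',y)^2 \geq d(x, \mathcal B_s)^2 + d(y, \mathcal A_s)^2.
$$
Summing over $s$ and using (\ref{eq:dist}), we find
$$
3\, d(x,y)^2 \geq \frac 5 3 \big(d(x, \mathcal B)^2 + d(y, \mathcal A)^2\big).
$$
When $y$ is the projection of $x$ to $\mathcal B$, this becomes $d(y, \mathcal A)^2 \leq \frac 4 5\, d(x, \mathcal B)^2$. The symmetric inequality holds as well. Projecting alternately to $\mathcal B$ and to $\mathcal A$ thus produces a Cauchy sequence. Its limit lies in $\mathcal A \cap \mathcal B$, and is fixed by $\Gamma$.
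\end{proof}

\section{Local actions and twists}\label{sec:twists}

Let $\mathcal U$ be the set of permutations $g$ of the set $\Gamma$ with the following property: for each $\gamma \in \Gamma$ there exist $\alpha = \alpha(g,\gamma)$ and $\beta = \beta(g,\gamma)$ in $S$ such that
$$
g(\gamma a) = g(\gamma)\cdot{}^{\alpha}a \qquad \text{and} \qquad g(\gamma b) = g(\gamma)\cdot{}^{\beta}b
$$
for all $a \in A$ and $b \in B$. The pair $(\alpha, \beta)$ is unique, since $S$ acts faithfully on $A$. We call it the \textbf{local action} of $g$ at $\gamma$. The set $\mathcal U$ is a group, and we have
\begin{equation}\label{eq:cocycle}
\beta(gh, \gamma) = \beta(g, h(\gamma)) + \beta(h, \gamma),
\end{equation}
and similarly for $\alpha$. An element $g \in \mathcal U$ is determined by $g(1)$ and by its local actions. We identify $\Gamma$ with the group of left translations. These are exactly the elements of $\mathcal U$ whose local actions all vanish.

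Choose finite $S$-invariant generating sets of $A$ and $B$. Their union defines a connected locally finite Cayley graph of $\Gamma$, which is preserved by $\mathcal U$. Since $S$ is finite, the group $\mathcal U$ is closed in the automorphism group of that graph for the topology of pointwise convergence. Hence $\mathcal U$ is a totally disconnected locally compact group in which the stabilizer of the vertex $1$ is compact and open.

Let $\widehat V = \mathrm{Hom}(V, \mathbf F_2)$ be the compact dual of the elementary abelian $2$-group $V$. The group $A$ acts on it by $(a\varphi)(v) = \varphi(a^{-1}v)$. Let $\omega \colon S \times S \to \mathbf F_2$ be the non-zero alternating bilinear form. For $\varphi \in \widehat V$, we define $c_\varphi \colon A \to S$ by requiring that
$$
\omega(c_\varphi(a), s) = \varphi(av_s) \qquad \text{for all } s \in S.
$$
Finally we set $N = \ker(\pi_A)$, so that $\Gamma = N \rtimes A$.

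\begin{prop}\label{prop:twists}
There is a continuous injective homomorphism $\varphi \mapsto \tau_\varphi$ from $\widehat V$ to $\mathcal U$ with the following properties.
\begin{enumerate}[(i)]
\item The permutation $\tau_\varphi$ fixes the subset $A$ of $\Gamma$ pointwise. Its local action at $\gamma$ is $\big(0, c_\varphi(\pi_A(\gamma))\big)$.
\item We have $a\tau_\varphi a^{-1} = \tau_{a\varphi}$ for all $a \in A$.
\item The element $\tau_\varphi$ normalizes $N$, and $\tau_\varphi b \tau_\varphi^{-1} = {}^{c_\varphi(1)}b$ for all $b \in B$.
\end{enumerate}
\end{prop}

\begin{proof}
The kernel of the retraction $A * B \to A$ is the free product of the groups $aBa^{-1}$ with $a \in A$. The group $N$ is the quotient of that free product by the relations
\begin{equation}\label{eq:rel}
(ay)z(ay)^{-1} = aza^{-1} \qquad (a \in A,\ s \in S^*,\ y \in A_s,\ z \in B_s).
\end{equation}
Define an automorphism $\theta_\varphi$ of the free product by
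$$
\theta_\varphi(aba^{-1}) = a\cdot{}^{c_\varphi(a)}b\cdot a^{-1}.
$$
Let $a, s, y, z$ be as in (\ref{eq:rel}). Since $yv_s = v_s$, we have $\omega(c_\varphi(ay) - c_\varphi(a), s) = 0$, which means that $c_\varphi(ay) - c_\varphi(a) \in \{0, s\}$. Since ${}^s z = z$, the elements $c_\varphi(ay)$ and $c_\varphi(a)$ send $z$ to the same element of $B_s$. Thus $\theta_\varphi$ permutes the relations (\ref{eq:rel}) and descends to an automorphism of $N$. Moreover $\theta_{\varphi+\psi} = \theta_\varphi\theta_\psi$.

For $n \in N$ and $a \in A$, we set $\tau_\varphi(na) = \theta_\varphi(n)a$. This permutation fixes $A$ pointwise and commutes with right multiplication by $A$. For $b \in B$ we have
$$
\tau_\varphi(nab) = \theta_\varphi(n\cdot aba^{-1})\,a = \tau_\varphi(na)\cdot{}^{c_\varphi(a)}b.
$$
Hence $\tau_\varphi \in \mathcal U$, and (i) holds. The two sides of the equality in (ii) fix the vertex $1$. They also have the same local actions, because $c_\varphi(a^{-1}a') = c_{a\varphi}(a')$ for all $a' \in A$. This proves (ii). Assertion (iii) follows from the identity $\tau_\varphi(n\gamma) = \theta_\varphi(n)\tau_\varphi(\gamma)$, which says that $\tau_\varphi n \tau_\varphi^{-1} = \theta_\varphi(n)$.

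The homomorphism $\varphi \mapsto \tau_\varphi$ is continuous, since $\tau_\varphi(\gamma)$ depends on finitely many values of $\varphi$ for each given $\gamma$. If $\tau_\varphi = 1$, then $c_\varphi = 0$ by (i), so $\varphi$ vanishes on $Ae_1$. Lemma~\ref{lem:basic}(i) then gives $\varphi = 0$.
\end{proof}

We call the permutations $\tau_\varphi$ \textbf{twists}, and denote by $C_A \cong \widehat V$ the compact group that they form. Exchanging the roles of $A$ and $B$, we obtain a second compact group $C_B$, which is normalized by $B$ and normalizes $A$.

\section{Normal subgroups}\label{sec:normal}

Let $H$ be the closure of $\langle \Gamma, C_A, C_B\rangle$ in $\mathcal U$, and let $K$ be the stabilizer in $H$ of the vertex $1$. Then $K$ is an open profinite subgroup of $H$ containing $C_A$ and $C_B$. We have $H = \Gamma K = K\Gamma$ and $\Gamma \cap K = \triv$.

\begin{prop}\label{prop:normal}
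Let $M$ be a closed normal subgroup of $H$.
\begin{enumerate}[(i)]
\item If $M \cap K \neq \triv$, then $M = H$.
\item If $M \cap K = \triv$, then $M$ is contained in the subgroup $\ker(\pi_A) \cap \ker(\pi_B)$ of $\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
We first establish the implication
\begin{equation}\label{eq:implication}
A \leq KM \quad \Longrightarrow \quad C_A \leq M \ \text{ and } \ B \leq M.
\end{equation}
Assume that $A \leq KM$, and let $O$ be an open normal subgroup of the profinite group $KM/M$. The preimage of $O$ in $C_A$ is open and normalized by $A$. By Proposition~\ref{prop:twists}(ii), its annihilator is a finite $A$-invariant subgroup of $V$, which is zero by Lemma~\ref{lem:basic}(ii). Thus $C_A$ maps into $O$. Since $O$ is arbitrary, we have $C_A \leq M$. Now pick $\varphi$ with $\varphi(e_1) \neq 0$, so that $s = c_\varphi(1)$ is non-zero. For every $b \in B$, the group $M$ contains $b^{-1}\tau_\varphi b\tau_\varphi^{-1} = b^{-1}\cdot{}^s b$. Hence $B \leq M$ by Lemma~\ref{lem:basic}(iii). This proves (\ref{eq:implication}). By symmetry, it remains true when $A$ and $B$ are exchanged.

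\medskip\noindent
(i) Let $m \in M \cap K$ be non-trivial. There is a vertex $\gamma$ fixed by $m$ at which the local action of $m$ is non-zero. Indeed, the fixed point set of $m$ would otherwise be invariant under right multiplication by $A$ and $B$, and would be all of $\Gamma$. Replacing $m$ by $\gamma^{-1}m\gamma$, we may assume that $\gamma = 1$. By symmetry, we may also assume that $s = \alpha(m,1)$ is non-zero.

For each $a \in A$ we have $m(a) = {}^s a$, so that $({}^s a)^{-1}ma \in K$. Hence $a^{-1}\cdot{}^s a \in KM$. By Lemma~\ref{lem:basic}(iii), this implies that $A \leq KM$. From (\ref{eq:implication}) we deduce that $M$ contains $C_A$ and $B$. The symmetric implication then shows that it contains $C_B$ and $A$. Since $M$ is closed, it equals $H$.

\medskip\noindent
(ii) Let $m \in M$. Since $M$ is discrete and normal, the centralizer of $m$ in $H$ is open. There is therefore a finite subgroup $F \leq V$ such that $m$ commutes with $\tau_\varphi$ whenever $\varphi(F) = 0$. Put $s = \alpha(m,1)$ and $a_0 = \pi_A(m(1))$. For $a \in A$ we have $\tau_\varphi(a) = a$ and $\pi_A(m(a)) = a_0\cdot{}^s a$. By (\ref{eq:cocycle}) and Proposition~\ref{prop:twists}(i),
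$$
\beta(m\tau_\varphi, a) = \beta(m,a) + c_\varphi(a) \quad \text{and} \quad \beta(\tau_\varphi m, a) = c_\varphi(a_0\cdot{}^s a) + \beta(m,a).
$$
If $\varphi(F) = 0$, these two values coincide. Hence $c_\varphi(a) = c_\varphi(a_0\cdot{}^s a)$, and in particular $\varphi(ae_1) = \varphi(a_0\cdot{}^s(ae_1))$. This holds for every $\varphi$ vanishing on $F$, so the additive map
$$
L \colon V \to V, \qquad v \mapsto v - a_0\cdot{}^s v
$$
sends $Ae_1$ into $F$. By Lemma~\ref{lem:basic}(i), the image of $L$ is finite. On the other hand $L$ commutes with multiplication by $t^2+st$, which raises the degree of every non-zero vector. Therefore $L = 0$. Evaluating $L$ on the standard basis gives $a_0 = 1$, and evaluating it on $te_1$ then gives $s = 0$.

We have shown that $\alpha(m,1) = 0$ and $\pi_A(m(1)) = 1$. Symmetrically, we have $\beta(m,1) = 0$ and $\pi_B(m(1)) = 1$. The same conclusion applies to each conjugate $\gamma^{-1}m\gamma$ with $\gamma \in \Gamma$, so all local actions of $m$ vanish. Thus $m$ is the left translation by $m(1) \in \ker(\pi_A) \cap \ker(\pi_B)$.
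\end{proof}

We now define
$$
Q = \bigcap_{h \in H} h\Gamma h^{-1} \qquad \text{and} \qquad G = H/Q.
$$

\begin{cor}\label{cor:simple}
We have $Q \leq \ker(\pi_A) \cap \ker(\pi_B)$. The totally disconnected locally compact group $G$ is non-discrete, compactly generated and topologically simple, and it has (T). It contains $\Gamma/Q$ as a cocompact lattice.
\end{cor}

\begin{proof}
The group $Q$ is closed and normal in $H$, and $Q \cap K = \triv$. The first assertion thus follows from Proposition~\ref{prop:normal}(ii). By the same proposition, every proper closed normal subgroup of $H$ is contained in $\Gamma$, hence in $Q$. So $G$ is topologically simple.

The infinite profinite group $K$ maps isomorphically onto a compact open subgroup of $G$, which we again denote by $K$. In particular $G$ is not discrete. The set $K$ is a fundamental domain for $\Gamma/Q$, which is therefore a cocompact lattice. That lattice is finitely generated, and it has (T) by Proposition~\ref{prop:T}. Hence $G$ is compactly generated. It has (T) because a locally compact group containing a Kazhdan lattice is Kazhdan, see \cite[Theorem~1.7.1]{BHV}.
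\end{proof}

\section{Finite groups of twists and covolumes}\label{sec:covol}

We normalize the Haar measure of $G$ so that $K$ has measure $1$. The lattice $\Gamma/Q$ then has covolume $1$. For $n \geq 0$, let
$$
C_n = \{\tau_\varphi \mid \varphi(t^nV) = 0\} \leq C_A.
$$
This is a group of order $q^{3n}$. By Proposition~\ref{prop:twists}, it is normalized by $A$ and it normalizes $N$.

\begin{prop}\label{prop:covol}
For every subgroup $A' \leq A$ of finite index and every $n \geq 0$, the group $NA'C_n/Q$ is a cocompact lattice in $G$, of covolume $[A:A']\,q^{-3n}$. Assertions (i), (ii) and (iii) of Theorem~\ref{thm:main} hold.
\end{prop}

\begin{proof}
The product $A'C_n$ is a group normalizing $N$, so $NA'C_n$ is a subgroup of $H$. By Corollary~\ref{cor:simple} we have $Q \leq N$. The group $NA'$ has index $[A:A']$ in $\Gamma$. It has index $q^{3n}$ in $NA'C_n$, since $C_n \cap \Gamma = \triv$. The first assertion follows.

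The groups $\Lambda_n = \Gamma C_n/Q$ form a strictly ascending chain of cocompact lattices. This proves (i).

Every identity neighbourhood $U$ of $G$ contains an open normal subgroup $K'$ of $K$. Choose $n$ with $q^{3n} > [K:K']$, so that $C_n \cap K' \neq \triv$. Any $g \in G$ can be written as $g = h\gamma$ with $h \in K$ and $\gamma \in \Lambda_0$. Then $g\Lambda_ng^{-1} = h\Lambda_nh^{-1}$ contains the non-trivial subgroup $h(C_n \cap K')h^{-1}$ of $K'$. This proves (ii).

Let $\mathcal P$ be the set of monic irreducible polynomials in $k[t]$ whose degree is divisible by $3$. For $f \in \mathcal P$ we write $|f| = q^{\deg f}$. Let $\mathcal F \subset \mathcal P$ be finite. The group $\prod_{f \in \mathcal F} \SL_3(k[t]/(f))$ is generated by the elementary matrices of its factors, so $A$ maps onto it by the Chinese Remainder Theorem. Hence $A$ acts transitively on the product of the point sets of the corresponding projective planes. A point stabilizer $A'$ has index $\prod_{f \in \mathcal F}(|f|^2 + |f| + 1)$. Taking $n = j + \frac 2 3 \sum_{f \in \mathcal F}\deg f$ for an integer $j \geq 0$, we obtain a cocompact lattice of covolume
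$$
q^{-3j}\prod_{f \in \mathcal F}\big(1 + |f|^{-1} + |f|^{-2}\big).
$$
There are at least $q^d/(2d)$ monic irreducible polynomials of degree $d$, so the series $\sum_{f \in \mathcal P} \log(1 + |f|^{-1} + |f|^{-2})$ diverges. Its terms are positive and tend to $0$, so its finite subsums are dense in $[0,\infty)$. The covolumes displayed above are thus dense in $[q^{-3j}, \infty)$ for each $j$. This proves (iii), and Theorem~\ref{thm:main} is established.
\end{proof}

\section{Other coefficient rings}

The commutativity of $R$ plays no essential role. Allowing other rings gives the following complement.

\begin{prop}
For every countable group $D$, there is a non-discrete, compactly generated, topologically simple, totally disconnected locally compact Kazhdan group satisfying assertions (i), (ii) and (iii) of Theorem~\ref{thm:main}, and such that $D$ embeds in $\Lambda_0$.
\end{prop}

\begin{proof}
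By \cite{NN}, the group $D$ embeds in the commutator subgroup of a finitely generated group $D_1$. Let $R$ be the polynomial ring in a central variable $t$ over the group algebra $k[D_1]$. Let $A$ be the subgroup of $\mathrm{GL}_3(R)$ generated by the elementary matrices. The group $S$ acts through the variable $t$, and we define $V$, $A_s$ and $\Gamma$ as before.

The proofs of Lemmas~\ref{lem:basic} and~\ref{lem:Heis} are unchanged. In the proof of Proposition~\ref{prop:angles}, we take $X_2 = x_{23}(W)$, where $W$ is the $k$-span of $1$ and of a finite symmetric generating set of $D_1$. The subring considered there then contains $k[D_1]$ and $t$, so it is again equal to $R$. Apart from those three statements, Sections~\ref{sec:T}--\ref{sec:normal} only use that $t^2+st$ is central and raises degrees. They therefore apply as they stand.

The augmentation $k[D_1] \to k$ induces compatible surjections $A \to \SL_3(k[t])$ and $V \to k[t]^3$. In Section~\ref{sec:covol}, we let $C_n$ consist of the twists $\tau_\varphi$ such that $\varphi$ factors through $(k[t]/(t^n))^3$. The proof of Proposition~\ref{prop:covol} then goes through.

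By Whitehead's lemma, the group $A$ contains $\delta(g) = \mathrm{diag}(g, g^{-1}, 1)$ for every $g \in D_1$. It thus contains
$$
\delta(g)\,\delta(h)\,\delta(hg)^{-1} = \mathrm{diag}(ghg^{-1}h^{-1}, 1, 1)
$$
for all $g, h \in D_1$. Hence $D$ embeds in $A$. Since $Q \leq \ker(\pi_A)$, the group $A$ embeds in $\Lambda_0 = \Gamma/Q$.
\end{proof}

\begin{rmk}
The stabilizer in $H$ of the subset $A \subset \Gamma$ is the open subgroup $AK$. Its image in $G$ is proper because $QA \leq \ker(\pi_B)$, and non-compact because $A$ embeds in $\Lambda_0$. In the simple groups arising from isotropic simple algebraic groups over non-Archimedean local fields, all proper open subgroups are compact by a theorem of Tits, see \cite{Prasad}. So $G$ is not one of them. We are not aware of an earlier example of a non-discrete, totally disconnected, topologically simple Kazhdan group that has a cocompact lattice and is not of that algebraic kind. We do not know whether $Q$ is trivial, or whether $G$ is abstractly simple. We also do not know whether the Kazhdan--Margulis theorem can fail in a simple Kazhdan group that is compactly presented.
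\end{rmk}

\begin{thebibliography}{99}

\bibitem{BK}
H.~Bass and R.~Kulkarni, \emph{Uniform tree lattices}, J. Amer. Math. Soc. \textbf{3} (1990), 843--902.

\bibitem{BHV}
B.~Bekka, P.~de~la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, New Mathematical Monographs, vol.~11, Cambridge University Press, 2008.

\bibitem{BM}
M.~Burger and S.~Mozes, \emph{Groups acting on trees: from local to global structure}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{92} (2000), 113--150.

\bibitem{BM_Wang}
M.~Burger and S.~Mozes, \emph{Lattices in products of trees and a theorem of H.~C.~Wang}, Bull. Lond. Math. Soc. \textbf{46} (2014), 1126--1132.

\bibitem{Caprace}
P.-E.~Caprace, \emph{A sixteen-relator presentation of an infinite hyperbolic Kazhdan group}, arXiv:1708.09772.

\bibitem{CLB}
P.-E.~Caprace and A.~Le Boudec, \emph{Bounding the covolume of lattices in products}, Compos. Math. \textbf{155} (2019), 2296--2333.

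\bibitem{DJ}
J.~Dymara and T.~Januszkiewicz, \emph{Cohomology of buildings and of their automorphism groups}, Invent. Math. \textbf{150} (2002), 579--627.

\bibitem{EJ}
M.~Ershov and A.~Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010), 303--347.

\bibitem{FHT}
B.~Farb, G.~C.~Hruska and A.~Thomas, \emph{Problems on automorphism groups of nonpositively curved polyhedral complexes and their lattices}, in: Geometry, rigidity, and group actions, University of Chicago Press, 2011, 515--560.

\bibitem{Kassabov}
M.~Kassabov, \emph{Subspace arrangements and property T}, Groups Geom. Dyn. \textbf{5} (2011), 445--477.

\bibitem{KM}
D.~A.~Kazhdan and G.~A.~Margulis, \emph{A proof of Selberg's hypothesis}, Mat. Sb. (N.S.) \textbf{75} (1968), 163--168.

\bibitem{NN}
B.~H.~Neumann and H.~Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. \textbf{34} (1959), 465--479.

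\bibitem{Prasad}
G.~Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France \textbf{110} (1982), 197--202.

\bibitem{Thomas06}
A.~Thomas, \emph{Lattices acting on right-angled buildings}, Algebr. Geom. Topol. \textbf{6} (2006), 1215--1238.

\bibitem{Thomas12}
A.~Thomas, \emph{Existence, covolumes and infinite generation of lattices for Davis complexes}, Groups Geom. Dyn. \textbf{6} (2012), 765--801.

\bibitem{Wang67}
H.~C.~Wang, \emph{On a maximality property of discrete subgroups with fundamental domain of finite measure}, Amer. J. Math. \textbf{89} (1967), 124--132.

\bibitem{Wang72}
H.~C.~Wang, \emph{Topics on totally discontinuous groups}, in: Symmetric spaces, Pure and Appl. Math., vol.~8, Dekker, 1972, 459--487.

\end{thebibliography}

\end{document}
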